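\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\def\CP{\mathbb{CP}^n}
\def\Cc{\mathbb{C}}
\def\Rr{\mathbb{R}}
\def\Ss{\mathbb{S}}
\def\Bb{\mathbb{B}}
\def\dd{\mathrm{d}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Embedded CMC hypersurfaces in convex balls of complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed embedded hypersurface of constant mean curvature in
$\CP$ which lies in a closed geodesic ball of radius $\pi/4$ is a geodesic
sphere. This is the analogue of Alexandrov's theorem in the hemisphere. It
requires no Hopf, convexity or stability hypothesis, and no bound on the mean
curvature. The proof combines the Euclidean convex hull of the Hopf lift with
a flux formula. Finally, we construct CMC tubes which show that the radius
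$\pi/4$ is optimal in every dimension $n\ge2$.
\end{abstract}
\vspace{0.3cm}

{\small\noindent{\bf Keywords:} constant mean curvature, Alexandrov theorem,
complex projective space, flux formula

\noindent{\bf MSC 2020:} 53C42, 53A10, 53C24.}

\section{Introduction}

A.~D.~Alexandrov \cite{A} proved that a closed embedded hypersurface with
constant mean curvature (CMC) in Euclidean space, in hyperbolic space or in a
hemisphere is a geodesic sphere. Geodesic spheres have constant mean curvature
in every symmetric space of rank one, and it is a natural question, raised for
instance in \cite{W}, whether the theorem persists there. In the compact
spaces the position of the hypersurface must be restricted, as it is in the
round sphere. We consider the complex projective space $\CP$, $n\ge 2$, with
holomorphic sectional curvature $4$ and diameter $\pi/2$. The earlier results
concern {\it Hopf hypersurfaces}, those for which $JN$ is a principal
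direction, where $N$ is the unit normal and $J$ the complex structure.
Following work of V.~Miquel \cite{Mi} and A.~Borisenko \cite{Bo}, X.~Wang
obtained this statement:

\vspace{0.3cm}
\noindent{\bf Theorem.} (Theorem F, \cite{W}) {\it A closed embedded CMC
hypersurface of $\CP$ which is Hopf and is disjoint from a hyperplane is a
geodesic sphere.}
\vspace{0.3cm}

Without the Hopf condition the classical methods are not available. There are
no totally geodesic hypersurfaces in $\CP$ in which to reflect. The integral
proofs of Reilly \cite{Re}, Montiel and Ros \cite{MR} and Brendle \cite{Br}
depend on conformal vector fields and on the umbilicity of the model
hypersurfaces, and the geodesic spheres of $\CP$ are not umbilical. Moreover,
the answer in a homogeneous space may differ from the expected one: J.~Liu and
X.~Ma \cite{LM} recently found embedded CMC tori in hemispheres of some Berger
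spheres.

The counterpart of the hemisphere in $\CP$ is the ball of radius $\pi/4$. Its
radius is the convexity radius, and it meets each complex line through its
centre in a hemisphere. We prove that Alexandrov's theorem holds in this ball.

\vspace{0.3cm}
\noindent{\bf Theorem.} (Theorem 3) {\it A closed connected embedded CMC
hypersurface of $\CP$, $n\ge2$, contained in a closed geodesic ball of radius
$\pi/4$ is a geodesic sphere.}
\vspace{0.3cm}

It fails in every larger ball. In particular, the Hopf condition cannot be
removed from Wang's theorem.

\vspace{0.3cm}
\noindent{\bf Theorem.} (Theorem 4) {\it For $n\ge2$, every geodesic ball of
$\CP$ with radius greater than $\pi/4$ contains embedded CMC hypersurfaces
diffeomorphic to $\Ss^1\times\Ss^{2n-2}$.}
\vspace{0.3cm}

The idea is to lift the domain $\Omega$ bounded by the hypersurface to
$\Ss^{2n+1}\subset\Cc^{n+1}$ and to take the convex hull of its complement in
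the sphere. The supporting hyperplanes assign to each point of $\Omega$ an
inscribed geodesic ball containing it. The variation of this ball is measured
by a symmetric tensor $M\ge0$. We build a vector field on $\Omega$ whose flux
through the boundary vanishes because the mean curvature is constant, and
whose divergence is positive wherever $M\neq0$. So the ball does not vary.

The paper is organized as follows. Section 2 studies the convex hull. Moving
the contact points in order to estimate an envelope is a technique from
\cite{ALL} and \cite{KK}, which we adapt to hypersurfaces of the sphere.
Section 3 contains the flux formula. Its first part extends to the interior of
$\Omega$ the conservation law for Killing fields of \cite{KKS}, by a
computation of Reilly type \cite{Re}. That part leaves a term linear in $M$,
which has no counterpart in space forms. We remove it by writing a derivative
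in the Hopf direction as a commutator of derivatives in the complex tangent
directions, a device familiar from CR geometry (see \cite{G}). Theorem 3 is
proved in Section 4, and Theorem 4 in Section 5.

\section{The convex hull of the Hopf lift}

\subsection{Notation}

On $\Cc^{n+1}$ we write $(w,w')=\sum w_j\bar w'_j$ and
$\la w,w'\ra=\mathrm{Re}\,(w,w')$, so that
$(w,w')=\la w,w'\ra+i\la w,iw'\ra$. A point of $\CP$ and a unit vector
representing it are denoted by the same letter. Then
$\cos\dist(p,q)=|(p,q)|$, and the Ricci tensor is $2n+2$ times the metric.
Tangent vectors at $p$ are identified with {\it horizontal} vectors, those
with $(e,p)=0$, and $J$ is multiplication by $i$. We put $w^\top=w-(w,p)p$.
Along a horizontal curve with velocity $e$, a horizontal field $w$ satisfies
\begin{equation}\label{conn}
w'=\nabla_ew-(w,e)\,p .
\end{equation}
Symmetric operators are identified with bilinear forms, $w\otimes w'$ is the
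operator $e\mapsto\la w',e\ra w$, and $|\cdot|$ on operators is the
Hilbert--Schmidt norm. The letters $c$ and $C$ denote positive constants.

Let $\Bb$ be the closed ball with centre $o$ and radius $\pi/4$. Let
$\Sigma\subset\Bb$ be a smooth, closed, connected, embedded hypersurface. The
open ball of radius $\pi/2$ about $o$ is diffeomorphic to $\Rr^{2n}$, so
$\Sigma$ bounds a connected open set $\Omega\subset\Bb$. Let $N$ be the outward
unit normal and $A=\nabla N$. We suppose that the mean curvature $H=\tr A$ is
constant. Let $\hat\Omega$ and $\hat\Sigma$ be the preimages in $\Ss^{2n+1}$.
The Hopf fibres are geodesics, so $\hat\Sigma$ also has mean curvature $H$. We
keep the letters $N$ and $A$ for it.

\subsection{Inscribed balls and regularity}

Put $\mathcal C=\Ss^{2n+1}\setminus\hat\Omega$. This compact set is invariant
under the circle action and has interior points in the sphere. Hence its
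convex hull $K$ is the unit ball of a circle invariant norm $f$ on
$\Cc^{n+1}$. We have $f=1$ on $\mathcal C$. Since unit vectors are extreme
points of the Euclidean ball, $f>1$ on $\hat\Omega$.

Let $p\in\hat\Omega$ and let $X$ be a subgradient of $f$ at $p$. Thus
$\la X,p\ra=f(p)$ and $\la X,\cdot\ra\le f$. By invariance, $(p,X)=f(p)$ and
$|(q,X)|\le1$ for $q\in\mathcal C$. Define
\[
x=\frac{X}{|X|},\qquad \cos r=\frac1{|X|},\qquad \tau=\tan r,\qquad
d=\dist(x,p),\qquad a=\dist(o,x).
\]
The open ball of $\CP$ with centre $x$ and radius $r$ lies in $\Omega$, and
$f(p)=\cos d/\cos r$. Prolonging the geodesic from $o$ to $x$, we get
\begin{equation}\label{position}
d<r,\qquad a+r\le\frac\pi4 .
\end{equation}
In particular $0<\tau\le1$.

By Carath\'eodory's theorem,
\[
\frac{p}{f(p)}=\sum_i\lambda_iq_i,\qquad q_i\in\mathcal C,\quad
\lambda_i>0,\quad\sum_i\lambda_i=1,
\]
with at most $2n+3$ terms. Necessarily $\la X,q_i\ra=1$. So $q_i$ lies on the
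boundary of the cap $\{\la X,\cdot\ra>1\}\subset\hat\Omega$. It follows that
$q_i\in\hat\Sigma$ and that
\begin{equation}\label{contact}
X=q_i-\tau N_i,\qquad N_i=N(q_i).
\end{equation}
If $q(t)$ is a curve in $\hat\Sigma$ with $q(0)=q_i$ and $q'(0)=w$, then
\begin{equation}\label{bi}
-\la X,q''(0)\ra=|w|^2-\tau\la Aw,w\ra=:b_i(w).
\end{equation}
The function $\la X,\cdot\ra$ on $\hat\Sigma$ has a maximum at $q_i$.
Therefore $b_i\ge0$, and $\tr b_i=2n-\tau H$.

Now let $p$ range over a compact subset of $\hat\Omega$. Then
\[
\sum_{i,j}\lambda_i\lambda_j|q_i-q_j|^2=2-2f(p)^{-2}\ge c .
\]
After relabelling, $\lambda_1$, $\lambda_2$ and $|q_1-q_2|$ are bounded away
from zero. So is $|\la q_2,N_1\ra|=|q_1-q_2|^2/(2\tau)$, by (\ref{contact}).
Hence the map
\[
\Rr^2\times\hat\Sigma\to\Cc^{n+1},\qquad
(\mu_1,\mu_2,q)\mapsto\mu_1q+\mu_2q_2,
\]
is a local diffeomorphism at $(\lambda_1,\lambda_2,q_1)$, with bounds that are
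uniform by compactness. Put $z=p/f(p)$. For $|w|\le c$ we may write
\[
z+w=\mu_1q+\mu_2q_2+\sum_{i\ge3}\lambda_iq_i,\qquad
0<\mu_1,\mu_2\le2,\quad |q-q_1|\le C|w| .
\]
Consequently
\begin{align*}
f(z+w)&\le\mu_1+\mu_2+\sum_{i\ge3}\lambda_i
=\la X,z+w\ra+\mu_1\big(1-\la X,q\ra\big)\\
&\le f(z)+\la X,w\ra+C|w|^2 .
\end{align*}
Since $f$ is convex and homogeneous, it is therefore locally $C^{1,1}$ on the
open cone over $\hat\Omega$, and $X$ is its Euclidean gradient.

\subsection{A trace inequality}

Suppose that $X$ is differentiable at $p\in\hat\Omega$, and let $F\ge0$ be the
Euclidean Hessian of $f$ there. For small $|t|$ we have $f(p+tq_i)=f(p)+t$.
So $F$ annihilates the real span of the $q_i$, which contains $p$. Let $U$ be
the orthogonal complement of this span and $X_U$ the component of $X$ in $U$.
Since $|X_U|^2\le|X|^2-f(p)^2<\tau^2$, the operator
$G_U=I-\tau^{-2}X_U\otimes X_U$ is positive definite on $U$.

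For $w\in U$ put
\[
w_i=w-\la w,N_i\ra N_i=w+\tau^{-2}\la w,X\ra(q_i-X).
\]
This vector is tangent to $\hat\Sigma$ at $q_i$. It equals $G_Uw$ modulo the
span of the $q_j$, and $|w_i|^2=\la G_Uw,w\ra$. Take curves $q_i(t)$ in
$\hat\Sigma$ with initial velocities $w_i$, and let
$z(t)=f(p)\sum\lambda_iq_i(t)$. Then $z(0)=p$ and $f(z(t))\le f(p)$. Expanding
to second order and using (\ref{bi}), we find
\[
f(p)\,F(G_Uw,G_Uw)\le\sum_i\lambda_i\,b_i(w_i).
\]
Let $w$ run through a basis of $U$ which is orthonormal for
$\la G_U\cdot,\cdot\ra$. For each $i$ the corresponding vectors $w_i$ are
orthonormal. Since $b_i\ge0$, summation gives
\begin{equation}\label{realtrace}
f(p)\,\big(\tr F-\tau^{-2}F(X,X)\big)\le2n-\tau H .
\end{equation}
This also holds if $U=0$, when $F=0$.

We now pass to $\CP$. To a negative function $u$ on $\Omega$ we associate
\begin{equation}\label{data}
\begin{gathered}
v=\nabla u,\qquad T=|v|,\qquad D=1+T^2,\qquad \xi=p-v,\qquad X=e^{-u}\xi,\\
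\rho^2=D-e^{2u},\qquad \sigma=1-\frac{T^2}{\rho^2}=\frac{1-e^{2u}}{\rho^2},
\qquad G=I-\frac{v\otimes v}{\rho^2},\\
M=I+v\otimes v-Jv\otimes Jv-\nabla v,\\
\Lambda=2ne^{2u}-D-H\rho e^u,\qquad E=\Lambda-\tr(GM).
\end{gathered}
\end{equation}
Note that $0<\sigma\le1$. By (\ref{conn}), along a horizontal curve with
velocity $e$,
\begin{equation}\label{dxi}
\xi'=Me+(v,e)\,\xi,\qquad X'=e^{-u}Me-\la Jv,e\ra\,iX .
\end{equation}

Take $u=-\log f$, regarded as a function on $\Omega$. Then $X$ in (\ref{data})
is the gradient of $f$, and $T=\tan d$, $\tau=e^{-u}\rho$. From (\ref{dxi})
and $F(ip)=iX$ we read, for horizontal $e$,
\[
F(e,e)=f\,\big(M(e,e)+\la Jv,e\ra^2\big),\qquad
F(e,ip)=-f\la Jv,e\ra,\qquad F(ip,ip)=f .
\]
Evaluating $F$ on $e+\la Jv,e\ra\,ip$ shows that $M\ge0$. Also
$\tr F=f(\tr M+D)$ and $F(X,X)=f^3M(v,v)$. Thus (\ref{realtrace}) says exactly
that $E\ge0$.

\subsection{Behaviour at the boundary}

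The function $u=-\log f$ is continuous on $\bar\Omega$ and vanishes on
$\Sigma$. Let $\delta=\dist(p,\Sigma)$ be small. There is a ball in $\Omega$
of fixed radius $r_0$, tangent to $\Sigma$ at the point nearest to $p$. It
defines a linear form which is at most $1$ on $\mathcal C$, and hence at most
$f$. So $f(p)\ge\cos(r_0-\delta)/\cos r_0$, and $-u\ge c\delta$. On the other
hand,
\[
-u=\log\frac{\cos d}{\cos r}\le\tau(r-d)\le\tau\delta .
\]
Therefore $\tau\ge c$ near $\Sigma$. If $p\to q\in\hat\Sigma$, any limit of
$X$ defines a cap in $\hat\Omega$ with $q$ on its boundary. As in
(\ref{contact}), this limit has the form $q-\tau N(q)$. We conclude that
$\rho\ge T\ge c$ near $\Sigma$, and that $\nu=v/T$ tends uniformly to $N$. The
level sets $\Sigma_t=\{u=-t\}$, for small $t>0$, are then $C^{1,1}$ normal
graphs over $\Sigma$ which converge to $\Sigma$ in $C^1$.

Put $m=\tr M-M(\nu,\nu)$. Since $\tr(GM)=m+\sigma M(\nu,\nu)$, we have
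$0\le m\le\Lambda\le C$. The mean curvature of the level sets is
\[
\dv\nu=\frac{2n-1-T^2-m}{T},
\]
so it is bounded. Near $\Sigma$ we have $\sigma=O(|u|)$ and
$\Lambda=2n-1-T^2-HT+O(|u|)$. Hence
\begin{equation}\label{layer}
E+\sigma\tr M=\Lambda-m+\sigma m=T(\dv\nu-H)+O(|u|).
\end{equation}
Extend $N$ smoothly to a neighbourhood of $\Sigma$. For almost every $t$, the
first variation formula on $\Sigma_t$ gives
\[
\int_{\Sigma_t}\la N,\nu\ra\dv\nu=\int_{\Sigma_t}\dv_{\Sigma_t}N .
\]
The right-hand side tends to $H|\Sigma|$ as $t\to0$. Since $\dv\nu$ is bounded
and $\la N,\nu\ra\to1$ uniformly, $\int_{\Sigma_t}(\dv\nu-H)\to0$. We integrate
(\ref{layer}) with the coarea formula, and collect the results of this section.

\vspace{0.3cm}
\noindent{\bf Theorem 1.} {\it The function $u=-\log f$ is negative and locally
$C^{1,1}$ in $\Omega$, and it vanishes on $\Sigma$. Almost everywhere, $M\ge0$
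and $E\ge0$. Moreover $T=\tan d$ and $a+d<\pi/4$, the function $\rho$ is
bounded away from zero near $\Sigma$, and
\begin{equation}\label{limit}
\lim_{\varepsilon\to0}\frac1\varepsilon
\int_{\{-2\varepsilon<u<-\varepsilon\}}(E+\sigma\tr M)=0 .
\end{equation}}

\section{A flux formula}

In this section $u$ is first an arbitrary smooth negative function on
$\Omega$. We use the quantities (\ref{data}), and we put $x=\xi/|\xi|$ and
$a=\dist(o,x)$.

\subsection{A vector field attached to the centres}

Consider the cubic vector field on $\Cc^{n+1}$
\[
V(\xi)=|\xi|^2(\xi,o)\,o-|(\xi,o)|^2\xi .
\]
It satisfies $V(t\xi)=|t|^2t\,V(\xi)$ for $t\in\Cc$, and $(V(\xi),\xi)=0$.
Define a vector field $Z$ and an operator $Q$ on $\Omega$ by
\[
Z=-e^{-4u}V(\xi)^\top,\qquad Qw=-e^{-4u}\big(\dd V_\xi(w)\big)^\top .
\]
By (\ref{dxi}),
\[
V(\xi)'=\dd V_\xi(Me)+\big(2\la v,e\ra+(v,e)\big)V(\xi).
\]
Also $\nabla_eV^\top=(V')^\top-(V,p)e$ and $(V,p)=(V^\top,v)$. Therefore
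\begin{equation}\label{dZ}
\nabla_eZ=-(Z,v)\,e-(e,v)\,Z+QMe .
\end{equation}

Next, let $\eta=MJZ$, regarded also as a $1$-form. The form
$\omega=\la iV(X),\dd X\ra$ on $\Cc^{n+1}$ is circle invariant and vanishes on
$iX$. Hence $\dd\omega(iX,\cdot)=0$. By (\ref{dxi}), the pull-back of $\omega$
under the map $p\mapsto X$ is $-\eta$. Using (\ref{dxi}) again, we obtain
\begin{equation}\label{deta}
\dd\eta(e,e')=\la JQMe,Me'\ra-\la JQMe',Me\ra .
\end{equation}

To make $Z$ and $Q$ explicit, put $\ell=(\xi,o)$, so that
$|\ell|^2=D\cos^2a$. Let
\[
\kappa=e^{-4u}D,\qquad y=\frac{V(\xi)^\top}{D}=\ell\,o^\top+\cos^2a\;v .
\]
Differentiating $V$, and using $\xi^\top=-v$, we find
\begin{equation}\label{Q}
Z=-\kappa y,\qquad Q=\kappa\Big(L+\frac2D\,R\Big),
\end{equation}
where
\[
Lw=\cos^2a\;w-(w,o^\top)\,o^\top,\qquad R=y\otimes v-v\otimes y .
\]
The operator $L$ is symmetric and commutes with $J$, and $R$ is skew. Finally,
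$V(\xi)=D\ell\,\big(o-(o,x)x\big)$ and $|o^\top|=\sin\dist(o,p)$. Thus
\begin{equation}\label{bounds}
|y|\le\sqrt D\,\sin a\cos a,\qquad L\ge\cos^2a-\sin^2\dist(o,p).
\end{equation}

\subsection{The first divergence}

Put
\[
S=GM+E\,I,\qquad \phi=\frac{e^{(2n+1)u}}{\rho},\qquad W=\frac v\rho,\qquad
\Pi=Jv\otimes Jv .
\]
From (\ref{data}) we get
\begin{equation}\label{drho}
\nabla\rho=\rho v-\frac{Mv}{\rho},\qquad \nabla W=\frac{I-\Pi-GM}{\rho},
\end{equation}
and therefore
\begin{equation}\label{S}
\frac S\rho=\big((\dv W)I-\nabla W\big)-\frac\Pi\rho
-\Big(2n\,\frac{1-e^{2u}}{\rho}+He^u\Big)I .
\end{equation}
For an operator field $\mathcal S$, let $\dv\mathcal S$ be the vector field
with $\la\dv\mathcal S,w\ra=\sum_i\la(\nabla_{e_i}\mathcal S)w,e_i\ra$, where
$(e_i)$ is an orthonormal basis. The Ricci identity and (\ref{drho}) give
\begin{align*}
\rho\,\dv\big((\dv W)I-\nabla W\big)&=-(2n+2)\,v,\\
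\rho\,\dv(\Pi/\rho)&=-(1-T^2)\,v-JMJv+\rho^{-2}\,\Pi Mv,\\
\rho\,\nabla\big((1-e^{2u})/\rho\big)&=-(1+e^{2u})\,v+\sigma Mv .
\end{align*}
Since $H$ is constant, (\ref{S}) yields
\begin{equation}\label{divS}
\rho\,\dv(S/\rho)=\Lambda v+JMJv-\rho^{-2}\,\Pi Mv-2n\sigma Mv .
\end{equation}
By (\ref{dZ}),
\begin{align*}
\tr(S\,\nabla Z)={}&\tr(SQM)-\la Z,v\ra\tr S-\la Z,Jv\ra\tr(SJ)\\
&-\la SZ,v\ra-\la SJZ,Jv\ra .
\end{align*}
The terms on the right are given by
\begin{gather*}
\tr S=\Lambda+(2n-1)E,\qquad \tr(SJ)=-\rho^{-2}M(v,Jv),\\
\la SZ,v\ra=\sigma M(v,Z)+E\la Z,v\ra,\qquad
\la SJZ,Jv\ra=M(Jv,JZ)+E\la Z,v\ra .
\end{gather*}
Now
\[
\phi^{-1}\dv(\phi SZ)=\la\rho\,\dv(S/\rho),Z\ra+\tr(S\,\nabla Z)
+(2n+1)\la SZ,v\ra .
\]
The terms in $\Lambda\la Z,v\ra$, $E\la Z,v\ra$, $M(v,Z)$ and $M(v,Jv)$ all
cancel, and we are left with
\begin{equation}\label{first}
\dv(\phi SZ)=\phi\,\big(\tr(SQM)-2M(Jv,JZ)\big).
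\end{equation}

\subsection{The second divergence}

The last term of (\ref{first}) is linear in $M$ and has no sign. We cancel it
with a field tangent to the level sets of $u$.

Write $v=T\nu$ with $|\nu|=1$, the choice of $\nu$ being arbitrary where
$v=0$. Let $P$ be the orthogonal projection onto $\{\nu,J\nu\}^\perp$, and let
$e_1,\dots,e_{2n-2}$ be an orthonormal basis of that space. The skew operator
$B=T^2JP$ is polynomial in $v$:
\[
Bw=T^2Jw-\la Jw,v\ra\,v-\la w,v\ra\,Jv .
\]
Differentiating this expression, and using the symmetry of $\nabla v$, we get
\begin{align*}
\dv B&=(\dv v)\,Jv-J\nabla_vv-\nabla_{Jv}v\\
&=(2n-2-\tr M)\,Jv+JMv+MJv\\
&=\big(2n-2-\tr(PM)\big)Jv+P(JMv+MJv).
\end{align*}
By (\ref{drho}), $\nabla\log\phi=2nv+\rho^{-2}Mv$. Since $Bv=0$,
\[
\la B\eta,\nabla\log\phi\ra=-(1-\sigma)\la\eta,PJMv\ra .
\]
Finally, the vectors $Je_j$ also form an orthonormal basis of
$\{\nu,J\nu\}^\perp$. So (\ref{deta}) gives
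\[
\tr(B\,\nabla\eta)=-\frac{T^2}2\sum_j\dd\eta(e_j,Je_j)
=-T^2\sum_j\la JQMe_j,MJe_j\ra .
\]
Adding the three contributions, we obtain
\begin{equation}\label{second}
\begin{aligned}
\phi^{-1}\dv(\phi B\eta)={}&\big(2n-2-\tr(PM)\big)M(Jv,JZ)\\
&+\la MJZ,P(MJv+\sigma JMv)\ra-T^2\sum_j\la JQMe_j,MJe_j\ra .
\end{aligned}
\end{equation}

We now define
\[
Y=\phi\,\big((n-1)SZ+B\eta\big).
\]
The linear terms of (\ref{first}) and (\ref{second}) cancel in $\dv Y$. We
insert (\ref{Q}) in the other terms. The skew operator $R$ does not contribute
to $\tr(SQM)=\tr(GMQM)+E\tr(QM)$, because $MGM$ and $M$ are symmetric. With
$\mathcal D=P(MJ-JM)$, its contribution to the last sum in (\ref{second}) is
given by
\begin{align*}
\sum_j\la JRMe_j,MJe_j\ra&=\la MJy,JPMv\ra-\la MJv,JPMy\ra\\
&=\la MJv,\mathcal Dy\ra-\la MJy,\mathcal Dv\ra .
\end{align*}

The field $Y$ is affine in $\nabla^2u$, with coefficients smooth in $(p,u,v)$.
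The computation above shows that $\dv Y$ is a polynomial of degree two in
$\nabla^2u$, again with coefficients smooth in $(p,u,v)$. A locally $C^{1,1}$
function is a limit of smooth functions in $C^1_{\rm loc}$ and in
$W^{2,2}_{\rm loc}$. Hence the formula extends to such functions, and we have
proved:

\vspace{0.3cm}
\noindent{\bf Theorem 2.} {\it Let $u$ be negative and locally $C^{1,1}$ in
$\Omega$. Then, in the sense of distributions,
\begin{equation}\label{divY}
\dv Y=\phi\kappa\,\big(\mathcal P+\mathcal R+(n-1)E\tr(LM)\big),
\end{equation}
where
\begin{align*}
\mathcal P={}&(n-1)\tr(GMLM)-T^2\sum_j\la JLMe_j,MJe_j\ra,\\
\mathcal R={}&\tr(PM)\,M(Jv,Jy)-\la MJy,P(MJv+\sigma JMv)\ra\\
&-\frac{2T^2}{D}\big(\la MJv,\mathcal Dy\ra-\la MJy,\mathcal Dv\ra\big).
\end{align*}
Moreover,
\begin{equation}\label{flux}
\la Y,v\ra=(n-1)\,\phi\,\big(\sigma M(v,Z)+E\la Z,v\ra\big).
\end{equation}}

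\section{Uniqueness of embedded CMC hypersurfaces}

We return to the function $u=-\log f$ of Theorem 1, and we put $k=n-1\ge1$.

\subsection{The sign of the divergence}

Here we use the radius $\pi/4$. We have $\dist(o,p)\le a+d<\pi/4$ and
$T=\tan d<1$. By (\ref{bounds}),
\[
L\ge\mu:=\cos^2a-\sin^2(a+d)=\cos(2a+d)\cos d>0 .
\]
Since $2a<\pi/2-2d$, we have $\sin2a\le\cos2d$ and $\cos(2a+d)\ge\sin d$.
Using (\ref{bounds}) and $D=\cos^{-2}d$, we find
\begin{equation}\label{key}
\frac{T|y|}{\mu}\le\frac{\cos2d}{2\cos^3d}
=\frac12\sqrt{(1-T^4)(1-T^2)}\le\frac12\sqrt{1-T^2}.
\end{equation}

Introduce the nonnegative numbers
\[
\alpha=|PM|,\qquad\beta=|MJ\nu|,\qquad\gamma=|M\nu|,\qquad
\zeta=|\mathcal D|/\sqrt2 .
\]
Then $|M|^2=\alpha^2+\beta^2+\gamma^2$. Since $\mathcal DJ=-J\mathcal D$, we
have $|\mathcal Dw|\le\zeta|w|$ for all $w$. Since $MJ-JM$ is symmetric,
$\sum_j|(MJ-JM)e_j|^2=2\zeta^2$.

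Write $|w|_L^2=\la Lw,w\ra$. As $L$ commutes with $J$,
\[
\sum_j\la JLMe_j,MJe_j\ra=\sum_j|Me_j|_L^2-\frac12\sum_j|(MJ-JM)e_j|_L^2 .
\]
Also
\[
\tr(GMLM)=\sum_j|Me_j|_L^2+|MJ\nu|_L^2+\sigma|M\nu|_L^2 .
\]
Put $\tilde\alpha=\sqrt{1-T^2}\,\alpha$. Since $k-T^2\ge k(1-T^2)$, it follows
that
\begin{equation}\label{P}
\mathcal P\ge\mu\,\big(k\tilde\alpha^2+k\beta^2+k\sigma\gamma^2
+T^2\zeta^2\big).
\end{equation}

To estimate $\mathcal R$ we use $|\tr(PM)|\le\sqrt{2k}\,\alpha$,
$|PMJy|\le\alpha|y|$ and $2T\le D$. Term by term,
\[
|\mathcal R|\le T|y|\,\Big((\sqrt{2k}+1)\,\alpha\beta+\sigma\alpha\gamma
+T\zeta(\alpha+\beta)\Big).
\]
Now apply (\ref{key}), together with $\sqrt{2k}+1\le5k/2$ and $\sigma\le1$:
\begin{align*}
\frac{|\mathcal R|}{\mu}
&\le\frac{5k}4\,\tilde\alpha\beta+\frac12\,\sigma\tilde\alpha\gamma
+\frac12\,T\zeta\tilde\alpha+\frac12\,T\zeta\beta\\
&\le\frac{5k}8(\tilde\alpha^2+\beta^2)
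+\Big(\frac{\sigma\gamma^2}2+\frac{\tilde\alpha^2}8\Big)
+\Big(\frac{T^2\zeta^2}2+\frac{\tilde\alpha^2}8\Big)
+\Big(\frac{T^2\zeta^2}2+\frac{\beta^2}8\Big).
\end{align*}
By Theorem 1, $E\ge0$ and $M\ge0$, so $E\tr(LM)\ge0$. From (\ref{divY}) and
(\ref{P}) we conclude that, almost everywhere,
\begin{equation}\label{positive}
\dv Y\ge\frac{k\,\phi\kappa\mu}8\,
\big((1-T^2)\alpha^2+\beta^2+\sigma\gamma^2\big).
\end{equation}
The right-hand side is positive wherever $M\ne0$.

\subsection{The flux through the boundary}

Near $\Sigma$ the quantities $\phi$, $v$ and $Z$ are bounded. Since $M\ge0$,
formula (\ref{flux}) gives
\[
|\la Y,v\ra|\le C\,(E+\sigma\tr M).
\]
The function $\chi_\varepsilon=\min\{1,(-u/\varepsilon-1)_+\}$ is Lipschitz and
has compact support in $\Omega$. By (\ref{limit}),
\[
\int_\Omega\chi_\varepsilon\dv Y
=\frac1\varepsilon\int_{\{-2\varepsilon<u<-\varepsilon\}}\la Y,v\ra
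\longrightarrow0\qquad\mbox{as }\varepsilon\to0 .
\]
Since $\chi_\varepsilon$ increases to $1$, the inequality (\ref{positive})
forces $M=0$ almost everywhere in $\Omega$.

The Hermitian matrix $(X_j\bar X_l)$ is a locally Lipschitz function on
$\Omega$. By (\ref{dxi}) its derivative vanishes almost everywhere, so it is
constant. This means that the centre $x\in\CP$ and the radius $r$ do not depend
on $p$, and
\[
u(p)=\log\frac{\cos r}{\cos\dist(x,p)}\qquad\mbox{on }\Omega .
\]
Since $u$ vanishes on $\Sigma$, this closed hypersurface is contained in the
geodesic sphere with centre $x$ and radius $r$, and hence coincides with it.
This proves our main result.

\vspace{0.3cm}
\noindent{\bf Theorem 3.} {\it Let $\Sigma$ be a closed connected embedded
hypersurface of constant mean curvature in $\CP$, $n\ge2$. If $\Sigma$ is
contained in a closed geodesic ball of radius $\pi/4$, then $\Sigma$ is a
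geodesic sphere.}

\section{Invariant CMC tubes}

The sphere $\partial\Bb$ contains closed geodesics of $\CP$. We perturb thin
tubes about one of them into CMC hypersurfaces. This is an elementary
equivariant case of the construction of Mazzeo and Pacard \cite{MP}. The
geodesic is degenerate, but its symmetries remove the kernel of the linearized
problem.

Use homogeneous coordinates $[z_0:z_1:z']$ with $z'\in\Cc^{n-1}$, and let
$o=[1:0:0]$. The isometries
\[
\mathcal T_t[z_0:z_1:z']=[z_0:e^{it}z_1:z'],\qquad t\in\Rr/2\pi\mathbb Z,
\]
move the point $q=[1:1:0]$ along a closed geodesic contained in $\partial\Bb$.
Its normal space at $q$ is $\Rr\oplus\Cc^{n-1}=\Rr^{2n-1}$. Let $\Gamma$ be the
compact group generated by $U(n-1)$, acting on $z'$, and by the isometry
\[
\iota[z_0:z_1:z']=[\bar z_1:\bar z_0:\bar z'].
\]
This group fixes the geodesic pointwise. On the normal space, $U(n-1)$ acts in
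the standard way on $\Cc^{n-1}$ and $\iota$ changes the sign of the summand
$\Rr$. So $\Gamma$ fixes no nonzero normal vector. Note also that $U(n-1)$
commutes with $\mathcal T_t$, and that
$\iota\mathcal T_t\iota\in\mathcal T_t\,U(n-1)$.

The map $(t,w)\mapsto\mathcal T_t(\exp_qw)$ gives coordinates on a tubular
neighbourhood of the geodesic. In them the metric coefficients $g_{jl}(w)$ do
not depend on $t$. For a positive $\Gamma$-invariant function $\psi$ on
$\Ss^{2n-2}$ and small $\varepsilon>0$, consider
\[
\Sigma_{\varepsilon,\psi}=\big\{\mathcal T_t\big(\exp_q(\varepsilon\psi(\theta)
\theta)\big):\ t\in\Rr/2\pi\mathbb Z,\ \theta\in\Ss^{2n-2}\big\}.
\]
This is an embedded copy of $\Ss^1\times\Ss^{2n-2}$, invariant under all
$\mathcal T_t$ and under $\Gamma$. Let $\mathcal H(\varepsilon,\psi)$ be
$\varepsilon$ times its mean curvature. This is a $\Gamma$-invariant function
of $\theta$.

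After rescaling both $t$ and $w$ by $\varepsilon$, we see that
$\mathcal H(\varepsilon,\psi)$ is the mean curvature of
$\{w=\psi(\theta)\theta\}$ for the metric with coefficients
$g_{jl}(\varepsilon w)$. Hence $\mathcal H$ extends smoothly across
$\varepsilon=0$, as a map from $\Gamma$-invariant $C^{2,1/2}$ functions near
$1$ to $\Gamma$-invariant $C^{0,1/2}$ functions. At $\varepsilon=0$ the metric
is the flat product $\Rr\times\Rr^{2n-1}$. Therefore
\[
\mathcal H(0,1)=2n-2,\qquad
\partial_\psi\mathcal H(0,1)=-\Delta_{\Ss^{2n-2}}-(2n-2).
\]
The kernel of this self-adjoint operator consists of the linear functions, and
no nonzero linear function is $\Gamma$-invariant. So the operator is an
isomorphism between the spaces of invariant functions. For small $\varepsilon$,
the implicit function theorem gives $\psi_\varepsilon$ with
$\mathcal H(\varepsilon,\psi_\varepsilon)=2n-2$ and $\psi_\varepsilon\to1$. By
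elliptic regularity $\Sigma_{\varepsilon,\psi_\varepsilon}$ is smooth. It has
constant mean curvature $(2n-2)/\varepsilon$ and lies within distance
$\pi/4+2\varepsilon$ of $o$. We have thus obtained:

\vspace{0.3cm}
\noindent{\bf Theorem 4.} {\it Let $n\ge2$. Every geodesic ball of $\CP$ with
radius greater than $\pi/4$ contains, for all sufficiently large $H$, an
embedded hypersurface of constant mean curvature $H$ diffeomorphic to
$\Ss^1\times\Ss^{2n-2}$. In particular, the radius in Theorem 3 is optimal.}

\end{document}
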